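\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fy}{\mathfrak y}
\newcommand{\gu}{\mathfrak u}
\newcommand{\sx}{\mathsf x}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

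\title{Soliton resolution in the subsonic cone near stable travelling waves for general nonlinear Schr\"odinger equations with non-zero condition at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berthoumieu proved that travelling waves of one-dimensional defocusing Schr\"odinger equations are asymptotically stable, weakly and in their own frame, when their speed is close to the sound speed $c_s$. We describe the solution in every cone $|x|\le\gamma t$ with $\gamma<c_s$. A small perturbation in the energy space of a stable, non-degenerate and non-vanishing wave of any subsonic speed resolves there into a sum of decoupled travelling waves. The same holds for every solution of small energy. The nonlinearity is only assumed to be of class $C^2$, with a non-zero Korteweg--de Vries coefficient.
\end{abstract}

\section{Introduction}

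We consider
\begin{equation}\label{NLS}\tag{NLS}
i\p_t\psi+\p_x^2\psi+\psi f(|\psi|^2)=0,\qquad |\psi(t,x)|\to1\ \text{ as }|x|\to\infty,
\end{equation}
on the line, under the assumption
\begin{equation}\label{H}\tag{H}
f\in C^2(\R_+),\qquad f(1)=0,\qquad f'(1)<0,\qquad k:=2f''(1)+6f'(1)\ne0 .
\end{equation}
This covers $f(\rho)=1-\rho^r$ for all integers $r\ge1$, where $r=1$ is the integrable Gross--Pitaevskii equation. The sound speed is $c_s=\sqrt{-2f'(1)}$. The energy set $\{\psi\in H^1_\loc:\psi',\,1-|\psi|^2\in L^2\}$ carries the distance
\[
d(\psi_1,\psi_2)=\|\psi_1-\psi_2\|_{L^\infty(-1,1)}+\big\||\psi_1|^2-|\psi_2|^2\big\|_{L^2}+\|\psi_1'-\psi_2'\|_{L^2}.
\]
The Cauchy problem is locally well posed in $\psi_0+H^1$ and propagates $H^2$ regularity. It conserves $\int|\p_x\psi|^2+F(|\psi|^2)$, where $F(\rho)=\int_\rho^1f$ (see \cite{Ga}).

To a non-vanishing $\psi=|\psi|e^{i\varphi}$ we attach $Q=(\eta,v)=(1-|\psi|^2,-\p_x\varphi)\in\X:=H^1\times L^2$ and the momentum $p(Q)=\frac12\int\eta v$. A \emph{dark soliton} will mean a non-constant, non-vanishing travelling wave $\gu_c(x-ct)$ of finite energy with $|c|<c_s$. Its variables $Q_c$, taken even, solve
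\begin{equation}\label{TW}
v_c=\frac{c\eta_c}{2(1-\eta_c)},\qquad \eta_c'^2=4(1-\eta_c)F(1-\eta_c)-c^2\eta_c^2 .
\end{equation}
Each dark soliton lies on a $C^1$ branch $c\mapsto Q_c$, and \eqref{H} provides \emph{transonic} branches of small solitons for $|c|$ near $c_s$ (Appendix~\ref{app}). A soliton is \emph{non-degenerate} if $\frac d{dc}p(Q_c)\neq0$. It is \emph{orbitally stable} if data close to $Q_c$ in $\X$ give global solutions which stay close to its translates. For smooth $f$ and $c\ne0$, this holds when $\frac d{dc}p(Q_c)<0$ \cite{Li,Ch}.

For the Gross--Pitaevskii equation, asymptotic stability in the frame of the wave is due to B\'ethuel, Gravejat and Smets \cite{BGS}, and to Gravejat and Smets \cite{GS} for the black soliton. Kowalczyk and Martel \cite{KM} gave another proof of the rigidity step, and Holmer and Malik \cite{HM} obtained time-integrated and strong local convergence. Asymptotics in cones are known for the same equation and localized data \cite{CJ,HZ}. For general $f$, Berthoumieu \cite{Be} proved asymptotic stability in the frame of the wave for $c$ close to $c_s$. He assumes $f\in C^{13}$, $k<0$, growth conditions, and $F(\rho)\ge c_s^2(1-\rho)^2/4$. A later preprint of his treats well-prepared chains (see the account in \cite[\S1.1]{HM}).

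An arbitrarily small perturbation in the energy space can carry any number of further solitons, in any position, and these stability theorems do not describe them. Our main result does, for waves of any speed.

\begin{thm}\label{main}
Assume \eqref{H}. Let $\gu^*$ be either the constant $1$, or an orbitally stable and non-degenerate dark soliton $\gu_{c^*}$. There is $\delta_*>0$ such that, if $d(\psi_0,\gu^*)\le\delta_*$, then the solution $\psi$ is global, and there are an at most countable family of dark solitons $\gu_{c_j}$ and $C^1$ functions $x_j,\vartheta_j$ with the following properties as $t\to+\infty$.
\begin{enumerate}
\item[(i)] We have $x_j'\to c_j$, $\vartheta_j'\to0$, and $|x_i-x_j|\to\infty$ for $i\ne j$.
\item[(ii)] The function $\psi_j=e^{-i\vartheta_j(t)}\psi(t,\cdot+x_j(t))$ tends to $\gu_{c_j}$ locally uniformly. Moreover $\p_x\psi_j\rightharpoonup\gu_{c_j}'$ and $1-|\psi_j|^2\rightharpoonup\eta_{c_j}$ in $L^2$.
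\item[(iii)] For every $\gamma<c_s$, only finitely many $j$ satisfy $|c_j|\le\gamma$, and
\[
\sup_{|x|\le\gamma t}\Big|1-|\psi(t,x)|^2-\sum_{|c_j|\le\gamma}\eta_{c_j}(x-x_j(t))\Big|\longrightarrow0 .
\]
\end{enumerate}
If $\gu^*=\gu_{c^*}$, one of the waves, labelled $j=0$, lies on the branch of $\gu_{c^*}$, and $c_0\to c^*$ as $d(\psi_0,\gu^*)\to0$. All the other waves lie on the transonic branches.
\end{thm}

\begin{rem}
The waves considered in \cite{Be} are non-degenerate and orbitally stable \cite{Be2}. Hence the main theorem of \cite{Be} is the case $j=0$ of (i) and (ii) for these waves. For $\gu^*=1$ no closeness to a soliton or to a chain is assumed, and $\delta_*$ does not depend on $\gamma$.
\end{rem}

\begin{rem}
We do not treat general large data, waves which vanish, or the case $k=0$. We say nothing about the sonic and supersonic regions, where the radiation lives. We do not claim that the speeds $c_j$ are distinct.
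\end{rem}

\subsection{The hydrodynamic framework}

We prove the following more precise statement. It also applies to solutions that stay near an unstable wave.

\begin{thm}\label{hydro}
Assume \eqref{H}. Let $Q^*$ be $0$ or a non-degenerate dark soliton $Q_{c^*}$, and let $\epsilon_*$ be small enough. Consider a non-vanishing solution of \eqref{NLS} on $\R_+$ such that
\begin{equation}\label{close}
\sup_{t\ge0}\ \inf_{a\in\R}\|Q(t)-Q^*(\cdot-a)\|_\X\le\epsilon_* .
\end{equation}
Then (i)--(iii) hold, with $|c_0-c^*|\le C\epsilon_*$ if $Q^*\neq0$. The other waves are transonic and satisfy $\sum\|Q_{c_j}\|_\X^2\le\epsilon_*^2$. Moreover, there are functions $c_j(t)\to c_j$ such that, for all $R>0$ and $\gamma<c_s$,
\begin{gather}
\int_1^\infty\|Q(t,\cdot+x_j(t))-Q_{c_j(t)}\|^2_{\X(-R,R)}\,dt<\infty,\label{locint}\\
\int_1^\infty\Big\|Q(t)-\sum_{|c_j|\le\gamma}Q_{c_j(t)}(\cdot-x_j(t))\Big\|^2_{\X(-\gamma t,\gamma t)}\frac{dt}t<\infty .\label{coneint}
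\end{gather}
\end{thm}

In particular, the resolution holds in the energy norm of the cone outside a set of times of finite logarithmic measure.

After a rescaling we assume that $c_s=1$. For $0<\la\le1$ we set
\[
s=\la^3t/2,\qquad y=\la(t-x),\qquad(\eta,2v)=\alpha\la^2(n,m),\qquad\alpha=-6/k .
\]
Let $b(n)=(1-\alpha\la^2n)^{-1}$. Define $G$ by $G(0)=G'(0)=0$ and $G''(n)=-4\alpha f''(1-\alpha\la^2n)$, so that $G''(0)=12-6\alpha$. For any pair $U=(n,m)$, put
\begin{align*}
F_1(U)&=2\la^{-2}(n-m)+2\alpha nm,\\
F_2(U)&=2\la^{-2}(m-n)+\alpha m^2+G(n)+2(b(n)n_y)_y-b'(n)n_y^2,\\
F_3(U)&=-\la^{-2}(n-m)^2-(3b(n)+nb'(n))n_y^2+2(nb(n)n_y)_y+2\alpha nm^2+\textstyle\int_0^nrG'(r)\,dr,\\
\E_1[U]&=n_s+\p_yF_1(U),\qquad\E_2[U]=m_s+\p_yF_2(U),\qquad\E_3[U]=(nm)_s+\p_yF_3(U).
\end{align*}
The hydrodynamical form of \eqref{NLS} is $\E_1=\E_2=0$. Regular pairs satisfy $\E_3=m\E_1+n\E_2$. By approximation, solutions also satisfy $\E_3=0$, which is the local conservation of momentum. We write
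\[
u=\tfrac12(n+m),\qquad\fe(U)=n^2+n_y^2+\la^{-2}(n-m)^2,\qquad[U]_y=\|u\|_{H^{-1}(y-1,y+1)} .
\]
We call $U$ \emph{$\varrho$-small} if $\la\le\varrho$ and $\la^3\|U\|_{L^2}^2+\la^5\|n_y\|_{L^2}^2\le\varrho^2$. This implies $\la^2\|n\|_{L^\infty}\le\varrho$, but $U$ itself may be very large. As $\varrho\to0$, the equation for $u$ formally becomes (see \cite{CR})
\begin{equation}\label{KdV}\tag{KdV}
q_s+\p_y(q_{yy}+3q^2)=0,
\end{equation}
with solitons $q_\sigma(y-\sigma s)$, where $q_\sigma=\frac\sigma2\sech^2(\sqrt\sigma y/2)$. In the new variables, $Q_c$ becomes a profile $S_\sigma=(N_\sigma,M_\sigma)$ with speed $\sigma=2(1-c)/\la^2$ and decay rate $\nu_\sigma=\sqrt{1-c^2}/\la$.

We work in two regimes. In the \emph{transonic regime}, $\varrho$ is small, $\sigma\in[\frac12,2]$, and constants depend only on $f$. In the \emph{fixed regime}, $\la=1$, $\sigma$ is close to $2(1-c^*)\in(0,4)$, and constants also depend on $Q_{c^*}$. A time is \emph{late} if it exceeds a threshold which may depend on the solution.

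\subsection{Sketch of the proof}

\subsubsection{Construction of the waves one after another}

A pair $U\in C([s_*,\infty),\X)$, bounded in $\X$, is \emph{almost conservative} if there is $\fr\in L^1(s_*,\infty)$ with
\begin{equation}\label{A3}
|\langle\E_3[U](s),\chi\rangle|\le\fr(s)\|\chi\|_{W^{2,\infty}} .
\end{equation}
This notion does not depend on $\la$, and we also use it in the variables $(t,x)$.

A \emph{cut} consists of $\iota\in\{0,1\}$ and of $C^1$ functions $\xi(t),c(t)$, defined for large $t$, such that $c'\to0$ and $\xi',c$ tend to the same limit $c_\infty\in(-1,1)$. Setting $Z=\iota Q_{c(t)}(\cdot-\xi(t))$ and $|Q|_\X^2=\eta^2+\eta_x^2+v^2$, we require for every $R$ that
\begin{equation}\label{cut}
\int^\infty\Big(c'^2+(\xi'-c)^2+\int_{x\ge\xi-R}e^{-\sqrt{1-c^2}|x-\xi|}\,|Q-Z|_\X^2\,dx\Big)dt<\infty .
\end{equation}
The \emph{remainder} of the cut is $\mathcal R=\Theta(x-\xi)(Q-Z)$. Here $\Theta$ is smooth, with $0\le\Theta'\le2$, $\Theta=0$ on $(-\infty,-1]$ and $\Theta=1$ on $\R_+$.

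\begin{lem}\label{gap}
For $\gamma<1$ there are $\epsilon>0$ and $0<\mu\le\sqrt{1-\gamma^2}$ with the following property. If $P=(P_1,P_2)$ is almost conservative and $\|P_1(t)\|_{L^\infty}\le\epsilon$ at late times, then
\[
\sup_{|c|\le\gamma}\int^\infty\!\!\int e^{-\mu|x-ct|}|P|_\X^2<\infty,\qquad\int^\infty\|P\|^2_{\X(-\gamma t,\gamma t)}\frac{dt}t<\infty,\qquad\sup_{|x|\le\gamma t}\int_t^{t+1}\!\!\int_{x}^{x+1}|P|_\X^2\to0 .
\]
\end{lem}

\begin{prop}\label{first}
Assume \eqref{close} with $Q^*=Q_{c^*}$. There is a cut with $\iota=1$ and $|c-c^*|+\|Q-Z\|_\X\le C\epsilon_*$, for which \eqref{cut} holds with $R=\infty$.
\end{prop}

\begin{prop}\label{next}
There is $\varrho_*>0$, depending only on $f$, with the following property. Given a cut with $1-c_\infty\le\varrho_*$ and $\limsup\|\mathcal R(t)\|_\X\le\varrho_*$, there is another cut $(\tilde\iota,\tilde\xi,\tilde c)$ such that:
\begin{enumerate}
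\item[(a)] the ratio $(1-\tilde c_\infty)/(1-c_\infty)$ equals $\frac45$ if $\tilde\iota=0$; if $\tilde\iota=1$, it lies in $[\frac34,1]$ and $\tilde Z$ is transonic;
\item[(b)] $\tilde\xi-\xi\to+\infty$ and $\int^\infty e^{-\sqrt{1-c^2}(\tilde\xi-\xi)}dt<\infty$;
\item[(c)] $(1-\Theta(x-\tilde\xi))(\mathcal R-\tilde Z)$ is almost conservative, and its first component tends to $0$ in $L^\infty$.
\end{enumerate}
\end{prop}

To prove Proposition~\ref{next}, we follow the first point beyond the cut at which the solution is not small on the scale $\la^2=2(1-c_\infty)$. We call it the front. Wherever a straight line touches the front from the quiet side, the solution is close to a soliton. This soliton cannot slow down, because everything behind it repels it. These two facts force it to persist forever.

\subsubsection{Liouville properties}

The first rigidity result assumes nothing as $y\to-\infty$. This is needed because $\|U\|_{L^2}$ is not bounded as $\la\to0$. Given a locally bounded function $Y$, we say that a real function $q\in L^\infty_\loc(\R,L^2_\loc)\cap L^2_\loc(\R,H^1_\loc)$ \emph{decays ahead of $Y$} if
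\begin{equation}\label{ahead}
\|q(s)\|^2_{L^2(y,y+1)}+\int_{s-1}^s\|q\|^2_{H^1(y,y+1)}\le Ce^{-(y-Y(s))/10}\qquad\text{for a.e. }s\text{ and all }y\ge Y(s)+4 .
\end{equation}

\begin{prop}\label{kdv}
Let $q$ be a distributional solution of \eqref{KdV} on $\R^2$ which decays ahead of $Y$. Assume that $\liminf_{s\to-\infty}Y(s)/s\ge V_-$ and $\limsup_{s\to+\infty}Y(s)/s\le V_+$, where $\frac12\le V_-\le V_+$. Then $q$ is smooth, $q\ge0$, and
\begin{equation}\label{pinch}
V_-\,q\le q_{yy}+3q^2\le V_+\,q .
\end{equation}
In particular, if $V_\pm=V$, then $q=0$ or $q=q_V(y-y_0-Vs)$.
\end{prop}

\begin{prop}\label{lin}
Let $e(s,z)$ solve one of the following linearized equations on $\R^2$, in the frame $z=y-Vs$.
\begin{enumerate}
\item[(a)] Equation \eqref{KdV} around $q_V$, with $V\in[\frac12,2]$. In this case set $\omega(z)=\min(e^{1.1\sqrt Vz},e^{z/10})$.
\item[(b)] The system $\E_1=\E_2=0$ with $\la=1$, around a non-degenerate dark soliton $S_V$. In this case set $\omega(z)=e^{\mu|z|}$ with any $\mu>0$.
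\end{enumerate}
Assume that $e$, and the $z$-derivative of its first component, lie in $L^2(\langle s\rangle^{-6}\omega\,ds\,dz)$. Then $e$ is a linear combination of the derivatives of the travelling wave with respect to its position and its speed.
\end{prop}

The combination of monotonicity and rigidity is due to Martel and Merle \cite{MM}, and was brought to this setting in \cite{BGS,Be}. We also use Kato's smoothing argument \cite{Ka}, the test function method of \cite{MP}, and a blow-up argument in the spirit of \cite{Si}. The proof of Proposition~\ref{kdv} draws on the theory of reflectionless and step-like potentials \cite{Ma,Ry} and on the diagonal Green function, as in \cite{KV}. Part (a) of Proposition~\ref{lin} reduces to a theorem of Pego and Weinstein \cite{PW}. Part (b) starts from a factorization of the linearized operator, as does \cite{KM}. For the role of the sign of the force between solitons, see \cite{Je}.

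\subsubsection{Proof of the resolution in the hydrodynamic variables}

Note first that $\eta$ is uniformly continuous on $\R_+\times\R$, since it is bounded in $H^1$ and $\p_t\eta$ is bounded in $H^{-1}$. Likewise, $v$ is uniformly continuous in time with values in $H^{-2}$. Convergence in $L^2$ on unit space-time boxes therefore implies uniform convergence for $\eta$ and weak convergence for $v$.

Let $\xi_0$ be the cut of Proposition~\ref{first}. If $Q^*=0$, take instead $\iota=\xi_0=c=0$, which is a cut by Lemma~\ref{gap}. Its remainder $\mathcal R_0$ is $O(\epsilon_*)$ in $\X$, and it is almost conservative by Lemma~\ref{trunc} below. Fix $\bar c$ close to $1$, with $\bar c>|c^*|$ if $Q^*\neq0$, and then take $\epsilon_*$ small. Lemma~\ref{gap} applies to $\mathcal R_0$ with $\gamma=\bar c$. It shows that $\xi_1=\bar ct$ is a cut with $\iota=0$.

We now apply Proposition~\ref{next} repeatedly, and obtain cuts $\xi_2,\xi_3,\dots$ with waves $Z_2,Z_3,\dots$. This is allowed, because each remainder is at late times $O(\epsilon_*+(1-\bar c)^{3/4})$ in $\X$. By \eqref{cut}, each cut with $\iota=1$ provides a soliton for which \eqref{locint} holds, with $x_j=\xi_j$, and $Q(t,\cdot+x_j)\rightharpoonup Q_{c_j}$. The cuts separate, so \eqref{close} gives $\sum_{j\ge2}\iota_j\|Q_{c_j}\|^2_\X\le\epsilon_*^2$. Since $\|Q_c\|_\X^2\ge(1-c)^{3/2}/C$, property (a) forces the speeds of the cuts to tend to $1$. We treat the region $x\le\xi_0$ by the symmetry $x\mapsto-x$. The bound on the sum then holds for both families together.

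It remains to prove (iii) and \eqref{coneint}. Finitely many intervals between consecutive cuts cover the cone. On $[\xi_l,\xi_{l+1}-1]$, the pair $Q-Z_l-Z_{l+1}$ is $\mathcal R_0$ if $l=0$, and is the pair in (c) otherwise. Lemma~\ref{gap} controls it in both cases. On $[\xi_{l+1}-1,\xi_{l+1}]$ we use \eqref{cut}. By (a) and (b), the tails of the other waves tend to $0$ in $\X$ on these intervals, and are square integrable in time. Finally, the waves with $|c_j|>\gamma$ are exponentially small in the cone. \qed

\subsubsection{Return to the classical variables}

Let $\varphi_{c_j}$ be the phase of $\gu_{c_j}$, and take $\chi\in C_c^\infty(-1,1)$ of integral $1$. Set
\[
\vartheta(t)=\int\chi(x)\big(\varphi(t,x+x_j(t))-\varphi_{c_j}(x)\big)dx .
\]
The weak convergence of $v$ shows that $\varphi(t,\cdot+x_j)-\vartheta\to\varphi_{c_j}$ locally uniformly, and (ii) follows. Next, $\p_t\varphi=f(|\psi|^2)-v^2+\p_x^2|\psi|/|\psi|$, and this expression equals $c_jv_{c_j}$ for the soliton. Hence
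\[
|\vartheta'|\le C\|Q(t,\cdot+x_j)-Q_{c_j}\|_{\X(-1,1)}+C|x_j'-c_j| .
\]
By \eqref{locint}, $\int_t^{t+1}|\vartheta'|\to0$, so that $\vartheta_j(t)=\int_t^{t+1}\vartheta$ is suitable. This completes the proof of Theorem~\ref{hydro}.

If $d(\psi_0,\gu^*)\to0$, then $\psi_0\to\gu^*$ locally uniformly and boundedly. Thus $\overline{\psi_0}\psi_0'\to\overline{\gu^*}(\gu^*)'$ in $L^2$, and $Q(0)\to Q^*$ in $\X$. Then \eqref{close} follows from orbital stability, or from the conservation of energy if $\gu^*=1$. This proves Theorem~\ref{main}. \qed

\section{Monotonicity and smoothing properties}

\subsection{The momentum flux}

In $F_3$, the term $2(nb(n)n_y)_y$ is the second derivative of a function bounded by $2n^2$ when $\la^2n$ is small. We always move these two derivatives onto the weight.

\begin{proof}[Proof of Lemma~\ref{gap}]
Take $\la=1$ and $\gamma<\gamma'<1$, and write $(n,m)$ for $P$. The form $(n-m)^2+Vnm$ is uniformly positive for $|V-2|\le2\gamma'$. If $\mu$ and $\epsilon$ are small and $w$ is a translate of $\sech(\mu y)$, we get $\int w(F_3-Vnm)\le-C^{-1}\int w\fe$. Let $\chi'=\sech(\mu\,\cdot)$. The bounded function
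\[
(s,y)\mapsto\int\chi(\cdot-y)\,nm+C\int_s^\infty\fr
\]
decreases along every line of such a slope $V$, at a rate at least $C^{-1}\int w\fe$. This gives the first bound. The second one follows by integration in $c$. Any point of the cone is joined by such lines to all sufficiently later points of the cone. The function above therefore has a limit at infinity in the cone, which gives the last assertion.
\end{proof}

\begin{lem}\label{flux}
In the transonic regime, let $w=\zeta^2\in W^{2,\infty}$ with $\zeta$ Lipschitz, and let $V\in[\frac14,2]$. Then
\begin{gather}
\int w(F_3-Vnm)\le-\frac15\int w\fe+2\int|w''|n^2+C_0\int w|n|^3,\label{kato}\\
\int\zeta^2|n|^3\le C\sup_{y\in\operatorname{supp}\zeta}[U]_y\ \|\zeta n\|_{H^1}^2+C\varrho\int\zeta^2\fe .\label{cubic}
\end{gather}
If $|w''|\le w$ and $V=2\la^{-2}$, the left-hand side of \eqref{kato} is non-positive.
\end{lem}

\begin{proof}
For \eqref{kato}, use $nm=n^2+n(m-n)$ and $|n|m^2\le2|n|^3+2\varrho\fe$. For the last assertion, use $(n-m)^2+2nm=|U|^2$ and $|n|\le\varrho\la^{-2}$. For \eqref{cubic}, observe that
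\[
|n|^3=n|n|u+\tfrac12n|n|(n-m)\le n|n|u+\tfrac14|n|^3+\tfrac14\varrho\fe .
\]
Then pair $u$ with $\zeta^2n|n|$ through a partition of unity at unit scale.
\end{proof}

We fix $\theta>0$ so small that two properties hold in the transonic regime. First, $[S_\sigma]_y\ge2\theta$ for $|y|\le1$. Second,
\begin{equation}\label{absorb}
C_0\int\zeta^2|n|^3\le10^{-3}\int(\zeta^2\fe+\zeta'^2n^2)\qquad\text{if }[U]_y\le2\theta\text{ on }\operatorname{supp}\zeta .
\end{equation}

\subsection{Subtracting a soliton}

In either regime, let $B=(N,M)=S_{\sigma(s)}(y-a(s))$ and $\e=U-B$. We write
\[
z=y-a,\qquad\varpi=e^{-\nu_\sigma|z|},\qquad\fm=|\dot\sigma|+|\dot a-\sigma|,\qquad|\chi|_2=|\chi|+|\chi'|+|\chi''| .
\]
By Lemma~\ref{sol}, $|\E_i[B]|\le C\fm\langle z\rangle\varpi$ for $i=1,2$. Expanding the fluxes gives
\begin{equation}\label{E12}
\E_i[\e]=\E_i[U]-\E_i[B]-\p_yK_i\qquad(i=1,2),
\end{equation}
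where
\begin{gather*}
K_1=2\alpha(N\e_2+M\e_1),\qquad K_2=2\alpha M\e_2+G(n)-G(N)-G(\e_1)+2(\beta\e_1')'-\tilde\beta\e_1'^2+r,\\
\beta=b(n)-b(\e_1),\qquad\tilde\beta=b'(n)-b'(\e_1),\qquad r=2(b(n)-b(N))N''+(b'(n)-b'(N))N'^2 .
\end{gather*}
Note that $|b'|\le C\la^2$, $|\beta|\le C\la^2\varpi$, $|\tilde\beta|\le C\la^4\varpi$ and $|r|\le C\la^2\varpi|\e_1|$. From $\E_3=m\E_1+n\E_2$ we obtain
\begin{equation}\label{E3}
\langle\E_3[\e],\chi\rangle=\langle\E_3[U],\chi\rangle-\langle\E_1[U],M\chi\rangle-\langle\E_2[U],N\chi\rangle-\int\chi(\e_2\E_1[B]+\e_1\E_2[B])-\T(\chi),
\end{equation}
where $\T(\chi)=\int\chi(\e_2K_1'+\e_1K_2')$. Integrating by parts,
\begin{equation}\label{T}
\begin{aligned}
\T(\chi)={}&\int\chi\Big(\alpha N'\e_2^2+2\alpha M'\e_1\e_2+N'\int_0^{\e_1}(\e_1-\tau)G''(N+\tau)\,d\tau-b'(n)N'\e_1'^2\Big)\\
&-\int\chi'\Big(\alpha N\e_2^2+2\alpha M\e_1\e_2+\int_0^{\e_1}\tau\big(G'(N+\tau)-G'(\tau)\big)d\tau-(3\beta+\e_1\tilde\beta)\e_1'^2\Big)\\
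&+2\int\chi''\beta\e_1\e_1'-\int(\chi\e_1)'r .
\end{aligned}
\end{equation}
In this form, \eqref{E3} extends by mollification to pairs that are continuous with values in $\X$. We read off that
\begin{equation}\label{T1}
|\T(\chi)|\le C\int|\chi|_2\,\varpi\,(\e_1^2+\la^2\fe(\e)).
\end{equation}
In the transonic regime $G''=12-6\alpha+o(1)$. Hence, for each $\delta>0$ and for $\varrho$ small,
\begin{equation}\label{T2}
\T(1)\ge6\int N'\e_1^2-\int\varpi\big(\delta\e_1^2+C_\delta\la^2\fe(\e)\big).
\end{equation}
Since $N'>0$ on the left, \eqref{T2} expresses the repulsion mentioned above.

\begin{lem}\label{trunc}
Let $U$ be the remainder of a cut in the variables $(s,y)$. Let $y=\Gamma(s)$ be the cut, and let $\varpi_0=e^{-\nu_0(s)|y-\Gamma|}$ be the weight in \eqref{cut}. There is $\fr\in L^1$ such that \eqref{A3} holds, and
\begin{equation}\label{A12}
\int\varpi_0|U|^2\le\fr,\qquad|\langle\E_i[U],\chi\rangle|^2\le\fr\int\varpi_0|\chi|_2^2\quad(i=1,2).
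\end{equation}
Moreover, an almost conservative pair $P$ remains so after multiplication by $1-\Theta(x-\xi)$, if $\xi'$ is bounded and $\int^\infty\|P\|^2_{\X(\xi-1,\xi)}dt<\infty$.
\end{lem}

\begin{proof}
Constants may depend on $\la$ here. Let $\fr$ be a large multiple of the integrand in \eqref{cut}, with $R=2$. Apply \eqref{E12}, \eqref{E3} and \eqref{T1} to the exact solution, with $B=Z$. This gives the bounds for $Q-Z$ and test functions supported in $x\ge\xi-1$. For the term $\tilde\beta\e_1'^2$, use the Sobolev inequality on unit intervals and the boundedness of $\|\e_1'\|_{L^2}$. Multiplication by a cut-off adds commutators supported in $\xi-1\le x\le\xi$. They are at least linear in the local $\X$-norm for $\E_1,\E_2$, and at least quadratic for $\E_3$. This also proves the last assertion.
\end{proof}

A \emph{$\varrho$-remainder} will mean the remainder of a cut, written at the scale $\la^2=2(1-c_\infty)$, which is $\varrho$-small for $s\ge s_*-1$. It satisfies \eqref{A3} and \eqref{A12}, and vanishes for $y\ge\Gamma+1$. Moreover $\dot\Gamma\to1$, and $\nu_0\le1.1$ at late times. In the rest of this section, $U$ is a $\varrho$-remainder with $\varrho$ small.

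\subsection{Local bounds}

Let $I=(y-3,y+3)$, and let $\phi\in C_c^\infty(I)$ be a standard bump equal to $1$ on $(y-1,y+1)$. The singular terms cancel in $F_1+F_2$, so that
\begin{equation}\label{us}
\|u_s\|_{H^{-2}(I)}\le C\Big(\|n\|_{H^1(I)}+\int_I(n^2+\la^2\fe)+\fr^{1/2}\Big).
\end{equation}
We have $|\frac d{ds}\|\phi u\|_{H^{-1}}^2|\le C\|u\|_{L^2(I)}\|u_s\|_{H^{-2}(I)}$ and $\|U\|_{L^2}\le\la^{-3/2}$. Using also \eqref{A3}, we deduce that
\begin{equation}\label{trace}
[U(s)]_y^2+\Big|\int\phi\,nm(s)\Big|\le C\int_{s-1}^s\Big(\int_I(\fe+|n|^3)+\fr\Big).
\end{equation}

The next lemma propagates bounds to the left, whatever the size of $\|U\|_{L^2}$. It relies on $k\neq0$.

\begin{lem}\label{KO}
Up to a translation in $(s,y)$, set $h(s)=\fr+\int_0^1(\fe+|n|^3)$. If $\int_{-2}^2h\le K$, then
\[
\int_{-1}^1\int_{-\infty}^0e^{y/40}(\fe+|n|^3)\le C(K).
\]
\end{lem}

\begin{proof}
Fix a large constant $\Lambda$. The density $u-\Lambda\la^2nm$ is $O(|U|)$. For $\varrho$ small, its flux $\frac12(F_1+F_2)-\Lambda\la^2F_3$ is the sum of a function bounded below by $n^2+(n-m)^2$ and of the second derivative of a function which is $O(|n|)$. Test this balance law with $\tau(s)^2e^{y/120}\Theta(-y)$, where $\tau\in C_c^\infty(-2,2)$ is non-negative and equals $1$ on $[-\frac32,\frac32]$. We get
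\[
\iint_{y<0}\tau^2e^{y/120}|U|^2\le C\iint_{y<0}\tau e^{y/120}|U|+C(K).
\]
By the Cauchy--Schwarz inequality, $A(s)=\int_{y<1}e^{y/120}|U|^2$ has integral at most $C(K)$ on $[-\frac32,\frac32]$.

Now let $\chi=e^{y/40}\Theta(-y)$ and
\[
\mathcal M=\int\chi nm,\qquad\mathcal B=\int\chi n^2,\qquad\mathcal D=\int_{y<0}\chi\fe,\qquad\mathcal C=\int_{y<0}\chi|n|^3 .
\]
By \eqref{A3}, $\dot{\mathcal M}+\mathcal D/80\le C(A+\mathcal C+h)$. If $\mathcal B\le4\int\chi(n-m)^2$, then $\mathcal C\le\varrho\la^{-2}\mathcal B\le C\varrho(\mathcal D+h)$. Otherwise $\mathcal B\le2\mathcal M$, and
\[
\mathcal C\le\|e^{y/80}n\|_{L^\infty(\R_-)}\int_{y<0}e^{y/80}n^2\le C(\mathcal{BD})^{1/4}\mathcal B^{1/4}A^{3/4}\le\delta\mathcal D+C_\delta A\mathcal M^{2/3}.
\]
In both cases, $\dot{\mathcal M}+(\mathcal D+\mathcal C)/C\le CA(1+\mathcal M_+^{2/3})+Ch$. Since $|\mathcal M|\le CA$, we have $|\mathcal M|\le C(K)$ at some time in each of $[-\frac32,-1]$ and $[1,\frac32]$. Gronwall's lemma concludes the proof.
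\end{proof}

\subsection{The front}

With $d\pi=\mathbf 1_{[s-1,s]}(s')e^{-|y'-y|/20}ds'dy'$, we define a seminorm and the \emph{front} by
\begin{gather*}
\N[U](s,y)=[U(s)]_y+\|U\|_{L^2(d\pi)}+\|n\|_{L^3(d\pi)},\\
X(s)=\frac s2+\max\Big(\{0\}\cup\Big\{y'-\frac{s'}2:\ s_*\le s'\le s,\ \N[U](s',y')\ge\theta\Big\}\Big).
\end{gather*}
The function $\N[U]$ is continuous, and its continuity in $s$ is uniform in $y$. The function $X(s)-s/2$ is non-decreasing and upper semicontinuous. We have $\N[U]\le\theta$ for $y\ge X(s)$, and $X(s)\le s+o(s)$. Let $\Phi(y)=\int_{-\infty}^y\sech(y'/10)\,dy'$.

\begin{lem}\label{mono}
As $s\to\infty$, uniformly in $y\ge X(s)$,
\begin{equation}\label{M}
\Big|\int\Phi(\cdot-y)\,nm(s)\Big|+\int_{s-1}^s\int\Phi'(\cdot-y)(\fe+|n|^3)\le Ce^{-(y-X(s))/10}+o(1).
\end{equation}
There is $D_0$, depending only on $f$, such that $\N[U](s,y)\le\theta/2$ for late $s$ and $y\ge X(s)+D_0$.
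\end{lem}

\begin{proof}
For $s'\le s$, let $\chi=\Phi(\cdot-y+(s-s')/4)$ and $w=\chi'$, so that $|w''|\le w/100$. Let $\ell(s')=X(s)-(s-s')/2$, which is at least $X(s')$. Use \eqref{kato} with $V=\frac14$, and \eqref{absorb} with $\zeta=\sqrt w\,\Theta(\cdot-\ell-1)$. This gives
\[
\frac d{ds'}\int\chi nm+\frac1C\int w(\fe+|n|^3)\le C\int_{-\infty}^{\ell+1}w|n|^3+C\fr\|\chi\|_{W^{2,\infty}(-\infty,\Gamma+2)} .
\]
Since $\N[U](s',\ell(s'))\le\theta$, the integral over $[s'-1,s']$ of the first term on the right is at most $Ce^{-(y-X(s))/10-(s-s')/40}$. The integral of the second term over $[s_*,s]$ tends to $0$ by dominated convergence. So does $\int\chi nm(s_*)$.

To obtain \eqref{M}, it remains to bound $\int\Phi(\cdot-y)nm(s)$ from below. For $s'\ge s$, move the weight with speed $2\la^{-2}$. By Lemma~\ref{flux}, the derivative of the integral is at most $C\fr$. The integral tends to $0$, as the weight leaves the support of $U$. Hence it is at least $-C\int_s^\infty\fr$ at time $s$.

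The last assertion follows from \eqref{M} and \eqref{trace}. The part $y'\le X(s)$ of the integrals in $\N$ is controlled by $\N[U](s,X(s))\le\theta$.
\end{proof}

\begin{lem}\label{compact}
Let $U_j$ be $\varrho_j$-remainders with $\varrho_j\to0$, translated so that a sufficiently late point $(s_j,y_j)$ becomes the origin. Assume that their fronts satisfy $X_j\le Y$ on $[-j,j]$, where $Y$ is locally bounded. Then a subsequence converges in $L^2_\loc(\R^2)$ to $(q,q)$, where $q$ solves \eqref{KdV} and satisfies \eqref{ahead} with $C$ depending only on $f$. If $q$ is bounded, then $\N[U_j-(q,q)]\to0$ locally uniformly.
\end{lem}

\begin{proof}
We take $s_j$ so late that $\int_{-j}^\infty\fr_j$ and the error in \eqref{M} tend to $0$. By Lemmas~\ref{mono} and \ref{KO}, the integrals $\int_{-T}^T\int e^{-|y|/40}(\fe(U_j)+|n_j|^3)$ are bounded for each $T$. Thus $n_j$ is bounded in $L^2_\loc H^1_\loc$, and $n_j-m_j\to0$ in $L^2_\loc$. By \eqref{us}, \eqref{trace} and the Aubin--Lions--Simon lemma, $u_j$ is precompact in $L^2_\loc H^{-2}_\loc$. So is $n_j$, which is then precompact in $L^2_\loc$ by interpolation. The flux $\frac12(F_1+F_2)$ tends to $q_{yy}+3q^2$ in the sense of distributions. The bound \eqref{ahead} follows from \eqref{M} and \eqref{trace}.

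Suppose now that $q$ is bounded. From $n^2\le2nu+(n-m)^2$ and \eqref{trace}, we get $\int_In_j^2\le C\|n_j\|_{H^1(I')}+\la^2\int_{I'}\fe(U_j)$ for a larger interval $I'$. Hence \eqref{us} gives
\[
\Big|\frac d{ds}\|\phi(u_j-q)\|_{H^{-1}}^2\Big|\le\|u_j-q\|_{L^2(I)}\,g_j+C\la^{1/2}\int_{I'}\fe(U_j),
\]
with $g_j$ bounded in $L^2_\loc(\R)$. Therefore $[U_j-(q,q)]_y\to0$ locally uniformly in $(s,y)$. Then \eqref{cubic}, applied to $U_j-(q,q)$, shows that $n_j\to q$ in $L^3_\loc$. The tails in $\N$ are controlled by the weighted bound above.
\end{proof}

\section{Proof of the Liouville properties}

\begin{proof}[Proof of Proposition~\ref{kdv}]
It is enough to prove \eqref{pinch} for slightly larger intervals $[V_-,V_+]$. After a translation, we may then take $Y(s)=\max(V_-s,V_+s)$, with $V_-\ge\frac14$.

\underline{Step 1. Smoothness.} We show by induction that $e^{y/40}q\in L^\infty_\loc H^{l-1}(R,\infty)\cap L^2_\loc H^l(R,\infty)$ for all $R$. This holds for $l=1$. Let $g$ and $P$ be difference quotients in $y$ of $\p_y^{l-1}q$ and $3\p_y^{l-1}(q^2)$. Then $g_s+g_{yyy}+P_y=0$. The weight $\chi=e^{y/20}\Theta(y-R-1)^2$ satisfies $\chi\le20\chi'$, so that
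\[
\frac d{ds}\int\chi g^2+2\int\chi'g_y^2\le C\int\chi'P^2+C\int_R^\infty e^{y/20}g^2 .
\]
For $l\ge2$, the right-hand side is bounded in $L^1_\loc$ by the induction hypothesis. For $l=1$, we use
\[
\int\chi'P^2\le C\|\sqrt{\chi'}g\|_{L^\infty}^2\le\delta\int\chi'g_y^2+C_\delta\int_R^\infty e^{y/20}g^2 .
\]
Integration against a cut-off in time completes the induction.

\underline{Step 2. The right solution.} Equation \eqref{KdV} is the compatibility condition of the Lax system
\begin{equation}\label{Lax}
\phi_{yy}=(\ka^2-q)\phi,\qquad\phi_s=q_y\phi-(2q+4\ka^2)\phi_y .
\end{equation}
The Wronskian of two solutions is constant on $\R^2$. For $\re\ka>-\frac1{100}$, the Volterra equation
\[
h(y)=1-\int_y^\infty\frac{1-e^{-2\ka(y'-y)}}{2\ka}\,q(s,y')h(y')\,dy'
\]
defines $h=h(s,y,\ka)$, holomorphic in $\ka$. It tends to $1$ as $y\to+\infty$ or $|\ka|\to\infty$. By \eqref{ahead}, there is $R$ such that $|h-1|\le\frac12$ for $y\ge Y(s)+R$. The function $\phi_+=e^{-\ka y+4\ka^3s}h$ solves \eqref{Lax}. Indeed, for $\re\ka>0$, its defect in the second equation solves the first one and is $o(\phi_+)$ at $+\infty$. The other values of $\ka$ follow by analyticity.

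\underline{Step 3. A left solution.} Let $\ka$ lie in the open first quadrant. For a solution $\phi$ of \eqref{Lax}, put $K=\im(\bar\phi\phi_y)/\im\ka^2$. Then $K_y=|\phi|^2$ and $K_s=4|\phi_y|^2+(2q-8\re\ka^2)|\phi|^2$. The potential $q$ can be eliminated:
\[
K_s+K_{yyy}+6\re(\ka^2)K_y=6|\phi_y|^2 .
\]
With $\zeta=\cos^2$ on $(-\frac\pi2,\frac\pi2)$, integration by parts gives
\[
\int\zeta^2\big(6|\phi_y|^2-(|\phi|^2)_{yy}\big)=6\int|(\zeta\phi)_y|^2-8\int\zeta^2|\phi|^2 .
\]
Hence $\int\zeta(r)^2K(s,y+r)\,dr$ is non-decreasing along the lines of slope $8+6\re\ka^2$.

Let $\phi^j$ be the solution with $(\phi,\phi_y)=(1,0)$ at $(s,y)=(-j,-j^2)$. Its function $K$ is increasing in $y$, and non-negative for $s=-j$, $y\ge-j^2$. By the monotonicity, $K>0$ on any compact set of $(s,y,\ka)$ for $j$ large. In other words, $m^j=\phi^j_y/\phi^j$ has positive imaginary part. On the other hand, $m_+=\p_y\phi_+/\phi_+$ satisfies
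\[
\im m_+=-\im(\ka^2)\,|\phi_+|^{-2}\int_y^\infty|\phi_+|^2<0 .
\]
Normalize $\phi^j$ by $\phi^j_y\phi_+-\phi^j\p_y\phi_+=1$. Then $\phi^j\phi_+=(m^j-m_+)^{-1}$ is bounded by $|\im m_+|^{-1}$. By Montel's theorem, a subsequence converges to a solution $\phi_-$ of \eqref{Lax}, holomorphic in $\ka$ and with the same Wronskian. The function $g=\phi_-\phi_+$ satisfies
\begin{equation}\label{g}
\im g\le0\quad\text{everywhere},\qquad|g|\le9/\im\ka\quad\text{for }y\ge Y(s)+R .
\end{equation}

\underline{Step 4. Analytic continuation.} If moreover $\re\ka<\frac1{100}$, we can write $\phi_-=\phi_+(-\ka)/(2\ka)+r(\ka)\phi_+(\ka)$. Then
\[
g=\frac{h(\ka)h(-\ka)}{2\ka}+r(\ka)\phi_+^2 .
\]
Since $\re(4\ka^3-V_-\ka)<0$, we have $|\phi_+|\to\infty$ along $y=V_-s+R$ as $s\to-\infty$. By \eqref{g}, $r=0$. Thus $2\ka g$ extends to an even holomorphic function near the imaginary axis.

Next, \eqref{Lax} gives $d(\phi_-/\phi_+)=\phi_+^{-2}(dy-(2q+4\ka^2)ds)$. For $\ka$ near a point of $(0,\sqrt{V_-}/2)$, the function $\phi_+^{-2}$ decays exponentially along the same half-line. Using \eqref{g}, we find
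\[
\frac{\phi_-}{\phi_+}(0,R)=\int_{-\infty}^0\frac{V_--2q-4\ka^2}{\phi_+^2}(s,V_-s+R)\,ds .
\]
The integral converges by \eqref{ahead}. It is holomorphic in $\ka$, and real for real $\ka$. The same is then true of the Cauchy data of $\phi_-$ at $(0,R)$, hence of $\phi_-$ at every point. For $\ka$ near a point of $(\sqrt{V_+}/2,\infty)$, we use the half-line $y=V_+s+R$, $s\ge0$. As a function of $Z=\ka^2$, the quantity $\mathcal G=2\ka g$ therefore extends holomorphically to $\mathbb C\setminus\Sigma$, where $\Sigma=[V_-/4,V_+/4]$.

\underline{Step 5. Conclusion.} By \eqref{g}, $-g$ is a Herglotz function of $Z$. Hence there is a finite measure $\mu=\mu_{s,y}\ge0$ on $\Sigma$ such that $\mathcal G-\int(Z-r)^{-1}d\mu(r)$ is entire. This function is $O(|Z|^{5/2}/|\im Z|)$ at infinity. The maximum principle on $|Z|=T$, after multiplication by $Z^2-T^2$, shows that it is a polynomial. It tends to $1$ as $Z\to-\infty$. Therefore
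\[
\mathcal G=1+\int_\Sigma\frac{d\mu(r)}{Z-r}=1+\frac{\mu_0}Z+\frac{\mu_1}{Z^2}+\cdots,\qquad\mu_l=\int r^ld\mu .
\]
As $y\to+\infty$, $\mathcal G(-1)\to1$, so that $\mu_0,\mu_1\to0$. Being a product of two solutions, $\mathcal G$ satisfies $\mathcal G_{yyy}=4(Z-q)\mathcal G_y-2q_y\mathcal G$. Identifying the powers of $Z$ gives $2\mu_0=q$ and $8\mu_1=q_{yy}+3q^2$. Now \eqref{pinch} is the inequality $V_-\mu_0\le4\mu_1\le V_+\mu_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}(a)]
We use the following theorem \cite[Section~2 and Theorem~4.2]{PW}. For $0<a<\sqrt{V/3}$, the operator $\p_z(-\p_z^2+V-6q_V)$ generates a $C_0$-semigroup on $L^2_a=L^2(e^{2az}dz)$. Zero is an isolated eigenvalue, with generalized eigenspace spanned by $q_V'$ and $\p_Vq_V$. The semigroup decays exponentially on the complementary spectral subspace.

Take $a=0.55\sqrt V$. The function $e^+=\Theta e$ solves $e_s^++e^+_{zzz}-Ve_z^+=P$, where $e^{\mu z}P\in L^2(\langle s\rangle^{-6}ds,H^{-1})$ for both $\mu=\frac1{20}$ and $\mu=a$. After conjugation by $e^{\mu z}$, the symbol of the free flow has real part $-3\mu\xi^2-\mu(V-\mu^2)$. With $\mu=\frac1{20}$, this shows that $e^+$ is the Duhamel integral of $P$ from $s=-\infty$. With $\mu=a$, it then shows that $e,e_z\in L^2(\langle s\rangle^{-6}ds,L^2_a)$. So $e$ evolves by the semigroup. Letting the initial time tend to $-\infty$ along a suitable sequence, we see that its complementary component vanishes.
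\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}(b)]
We use the original variables in the frame of the wave. The density $1-\eta$ and the velocity $-(2v+c)$ of the wave are $\rho=1-\eta_c$ and $-c/\rho$. Let $e_1,e_2$ be their perturbations, and put $j=\rho e_2-ce_1/\rho$. The linearized system is
\begin{equation}\label{linsys}
\p_te_1=-j',\qquad\p_tj=-\rho(Le_1)'+2c(j/\rho)' .
\end{equation}
Here $L$ is the sum of $-\p_x\rho^{-1}\p_x$ and of a potential which tends exponentially to $\nu^2=1-c^2$, and $L\rho'=0$. For a solution proportional to $e^{i\Omega t}$, with $\Omega\in\R\setminus\{0\}$, this is a fourth-order equation for $j$.

\underline{Step 1. Behaviour at infinity.} The characteristic equation is $(i\Omega-c\ka)^2=\ka^2-\ka^4$. The maps $\xi\mapsto c\xi\pm\xi\sqrt{1+\xi^2}$ are diffeomorphisms of $\R$. So there are exactly two imaginary roots, both simple, and a pair $\ka,-\bar\ka$ off the imaginary axis. For the latter, write $\ka=\sin w$ with $i\Omega=\sin w\,(c+\cos w)$ and $w=w_1+iw_2$. Taking real parts gives $\cos w_1\cosh2w_2=-c\cosh w_2$. Hence $|\re\cos w|\le|c|$, and $\re\ka^2\ge\nu^2$.

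A non-zero solution which decays at one end therefore behaves there, with its derivatives, like a multiple of $e^{-\mathsf p\nu|x|}$. Here $\mathsf p=\mathsf p_1+i\mathsf p_2$ satisfies $\mathsf p_1\ge1$ and $|\mathsf p_2|<\mathsf p_1$. Also $\mathsf p\neq1$, since $\Omega\ne0$.

\underline{Step 2. No non-zero solution decays at both ends.} Suppose that one does. Set $W=(\rho'e_1'-\rho''e_1)/\rho$, so that $W'=-\rho'Le_1$. On each half-line $\pm x>0$, take as variable $\tau=|1/\rho-1|$, which increases from $0$ as $|x|$ decreases. Denote $\p_\tau$ by a dot, and set
\[
\sx_1=j/\rho,\qquad\sx_2=\dot\sx_1,\qquad\sx_3=-i\operatorname{sgn}(\Omega\rho')W/\rho,\qquad\sx_4=\dot\sx_3-i\hat c\,\sx_1,
\]
where $\hat c=-c\operatorname{sgn}(\Omega\rho'\eta_c)$. Then \eqref{linsys} becomes
\[
\dot\sx_1=\sx_2,\qquad\dot\sx_2=\mathsf b\sx_3,\qquad\dot\sx_3=\sx_4+i\hat c\,\sx_1,\qquad\dot\sx_4=\mathsf a\sx_1+i\hat c\,\sx_2,
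\]
with $\mathsf a=|\Omega|\rho^3/|\rho'|>0$ and $\mathsf b=|\Omega|\rho^5/|\rho'|^3>0$. Write $\bar\sx_i\sx_l=g_{il}+ih_{il}$. Then $h_{14}-h_{23}$ is constant, and
\begin{equation}\label{cone}
\begin{aligned}
\dot g_{24}&=\mathsf bg_{34}+\mathsf ag_{12},&\qquad\dot g_{14}+\dot g_{23}&=\mathsf ag_{11}+\mathsf bg_{33}+2g_{24},\\
\dot g_{13}&=g_{14}+g_{23},&\dot g_{12}&=g_{22}+\mathsf bg_{13}.
\end{aligned}
\end{equation}
As $\tau\to0$, Step 1 gives $\sx_1\sim C\tau^{\mathsf p}$, $\tau\sx_2/\sx_1\to\mathsf p$, $\sx_3/(\tau\sx_1)\to\zeta$ and $\dot\sx_3/\sx_1\to(\mathsf p+1)\zeta$, for some $\zeta=\zeta_1+i\zeta_2\ne0$. Thus $h_{14}=h_{23}$, which yields $\hat c=\zeta_2+2\mathsf p_2\zeta_1$. It follows that
\[
\frac{g_{34}}{\tau|\sx_1|^2}\longrightarrow(\mathsf p_1+1)\zeta_1^2+\mathsf p_1\zeta_2^2-2\mathsf p_2\zeta_1\zeta_2>0 .
\]
Also $g_{12}>0$ for small $\tau$, and the four quantities differentiated in \eqref{cone} tend to $0$ as $\tau\to0$. They are therefore positive and increasing as long as $g_{34}>0$.

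At a first zero of $g_{34}$, we would have $\sx_3\neq0$ and $\sx_4=ir\sx_3$ with $r$ real. Then
\[
g_{24}=-rh_{23}=-rh_{14}=-r^2g_{13}\le0,
\]
which is impossible. Hence $g_{13}=\operatorname{sgn}(\Omega\rho')\im(\bar jW)/\rho^2$ has a positive limit on both sides of $x=0$. This is a contradiction, since $\im(\bar jW)$ is continuous and $\rho'$ changes sign.

\underline{Step 3. Conclusion.} Let $\mathbf j(\Omega,x)$ be the Fourier transform in time of $(j,j',j'',j''')$. It is a distribution in $\Omega$, it decays exponentially in $x$, and it solves the above equation written as a first-order system. Fix $\Omega_0\ne0$. The coefficients converge exponentially and the characteristic roots are simple. Hence, at each end, the adjoint system has three Jost solutions which are smooth in $\Omega$ near $\Omega_0$, grow subexponentially together with their $\Omega$-derivatives, and annihilate exactly the solutions decaying at that end. Their pairings with $\mathbf j$ are independent of $x$ and tend to $0$, so they vanish. By Step 2, these six solutions span the dual of $\mathbb C^4$. Thus $\mathbf j$ is supported in $\{\Omega=0\}$, and $e$ is a polynomial in $t$.

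Write the linearized flow as $\p_te=\mathcal Ae$. A decaying element of $\ker\mathcal A$ has $j=Le_1=0$, so it is a multiple of $Q_c'$. Also $\mathcal A\p_cQ_c=-Q_c'$. If $e$ had degree at least $2$, some $\p_cQ_c+rQ_c'$ would lie in the range of $\mathcal A$. But $\nabla p(Q_c)$ annihilates this range and $Q_c'$, whereas $\nabla p(Q_c)\cdot\p_cQ_c\ne0$. Hence $e$ is a combination of $Q_c'$ and $\p_cQ_c-tQ_c'$.
\end{proof}

\section{The dynamics close to a travelling wave}

\subsection{Modulation}

Let $V\in[\frac34,\frac54]$ and let $U$ be a $\varrho$-remainder in the transonic regime. In the fixed regime, let $V=2(1-c^*)$, let $U$ be the solution in \eqref{close}, and set $\fr=0$. We call $(s_0,y_0)$ an \emph{$(\epsilon,V)$-point} if
\[
\N\big[U-S_V(y-y_0-V(s-s_0))\big]\le\epsilon\qquad\text{for }|s-s_0|\le1/\epsilon,\quad|y-y_0-V(s-s_0)|\le1/\epsilon .
\]
An \emph{$\epsilon$-chain} of length $I\le\infty$ is a sequence of $(\epsilon,V)$-points $(s_0+i,y_i)$, $0\le i\le I$, with $|y_{i+1}-y_i-V|\le1$. In the proofs of this section we translate $s_0$ to $0$.

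Given a chain, let $(\sigma_i,a_i)$ minimize
\[
\int_{i-1}^{i+1}\int_{|y-y_i|\le10}\big(n-N_\sigma(y-a-\sigma(s-i))\big)^2
\]
over a fixed closed neighbourhood of $(V,y_i)$. Call $d_i^2$ the minimum, and set $z_i=y-a_i-\sigma_i(s-i)$ and $B^i=S_{\sigma_i}(z_i)$. By Lemma~\ref{sol}, the parametrization by $(\sigma,a)$ is uniformly bi-Lipschitz into $L^2$ of such boxes and of their overlaps. Hence
\[
d_i+|\sigma_i-V|+|a_i-y_i|\le C\epsilon,\qquad|\sigma_{i+1}-\sigma_i|+|a_{i+1}-a_i-\sigma_i|\le C(d_i+d_{i+1}).
\]
We glue the $\sigma_i$, and the functions $a_i+\sigma_i(s-i)$, by a smooth partition of unity in time. This defines $\sigma(s)$ and $a(s)$, hence $B$, $\e$ and $z$. On $[i,i+1]$ we have $\fm\le C(d_i+d_{i+1})$. Given $L$ and $A$, set
\[
\fy(s)=d_i^2+d_{i+1}^2+\int_{|z|\le L}\e_1^2\quad(i\le s<i+1),\qquad\fb(s)=\int_{\substack{|s'-s|\le A+1\\0\le s'\le I}}\Big(\fy+\int e^{-|z|/10}|\e|^2\Big)ds' .
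\]
Let $\omega$ be the weight of Proposition~\ref{lin} for the regime under consideration.

\begin{lem}\label{three}
Given $\delta,L>0$, there is $A\ge L$ such that, if $\epsilon$ and $\varrho$ (or $\epsilon_*$) are small, then for $0\le s_1<s_2\le I$,
\[
\Y:=\int_{s_1}^{s_2}\fy\le\delta\int_{s_1}^{s_2}\int_{|z|\le A}\omega\,\fe(\e)+C_A\Big(\fb(s_1)+\fb(s_2)+\int_{s_1}^{s_2}\fr\Big).
\]
\end{lem}

\begin{proof}
Let $\e^i=U-B^i$ and $h_i^2=d_i^2+\int_{i-1}^{i+1}\int_{|z_i|\le L+1}(\e_1^i)^2$. We claim that, for some integer $T$ and for small parameters,
\begin{equation}\label{blow}
h_i^2\le\delta\iint_{|s-i|,|z_i|\le T}\langle s-i\rangle^{-6}\omega(z_i)\,\fe(\e^i)+T\int_{|s-i|\le T}\fr .
\end{equation}
Otherwise, take counterexamples along which $T\to\infty$ and the small parameters tend to $0$. Then $h_i\to0$. After centring, $\fe(\e^i/h_i)$ is bounded in $L^1_\loc$, and $\fr/h_i^2\to0$ in $L^1_\loc$. Divide \eqref{E12} by $h_i$, noting that $\E_1[B^i]=\E_2[B^i]=0$. The terms which are at least quadratic in $\e^i$ tend to $0$ as distributions. As in Lemma~\ref{compact}, a subsequence of $\e^i_1/h_i$ converges strongly in $L^2_\loc$, while $\e_2^i/h_i$ converges weakly. In the transonic regime the two limits are the same function $e$, and $(K_1+K_2)/(2h_i)\to6q_Ve$. In both regimes, the limit is non-zero and satisfies the hypotheses of Proposition~\ref{lin}. It is therefore tangent to the family of solitons. By the minimality of $(\sigma_i,a_i)$, its first component is also orthogonal to the tangent space on the central box. This contradiction proves \eqref{blow}.

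For $|s-i|\le T$, the parameters of $B^i$ and $B$ differ by at most $C\langle s-i\rangle\sum_{|l-i|<|s-i|+1}d_l$, which is less than $1$ for $\epsilon$ small. Replacing $\e^i$ by $\e$ on the right of \eqref{blow} therefore costs $C\delta\sum_{|l-i|\le T}\langle l-i\rangle^{-2}d_l^2$, with $C$ independent of $T$. Sum over $s_1+T\le i\le s_2-T$ and take $A=T+1$. The remaining part of $\Y$ is bounded by $\fb(s_1)+\fb(s_2)$. It remains to absorb $C\delta\Y$ and to rename $\delta$.
\end{proof}

\subsection{The wave of arbitrary speed}

\begin{proof}[Proof of Proposition~\ref{first}]
We are in the fixed regime. By \eqref{close}, $n_s+Vn_y=-\p_y(F_1(U)-Vn)$ is $O(\epsilon_*)$ in $H^{-1}$. The position of the nearest soliton therefore advances by $V\tau+O(\epsilon_*)$ in a time $\tau\le1$. So, for any $\epsilon$, there is an infinite $\epsilon$-chain if $\epsilon_*$ is small, and $\|\e\|_\X+|\sigma-V|+\fm\le C\epsilon_*$.

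Since $0<V<4$ and $\inf(1-\alpha N)>0$, the form
\[
(\e_1-\e_2)^2+V\e_1\e_2-\alpha N\e_2^2-2\alpha M\e_1\e_2+C\varpi\e_1^2
\]
is uniformly positive for $C$ large. Also $b(\e_1)+\beta=b(n)$ is bounded below. For $\chi=\chi(z)$ with $w=\chi'>0$, formulas \eqref{E3} and \eqref{T} thus give
\[
\frac d{ds}\int\chi\e_1\e_2\le-\frac1C\int w\fe(\e)+C\int|\chi|\varpi\big(\fe(\e)+\fm\langle z\rangle|\e|\big)+C\int\Big(|w''|+\varpi w+\varpi\frac{w'^2}w\Big)\e_1^2 .
\]
We choose $\chi(0)=0$ and
\[
w=e^{\mu A}\big(\sech\mu(z-A)+\sech\mu(z+A)\big)\exp(-Ke^{-z^2}),
\]
with $\mu$ small. Then $|\chi|/w\le|z|e^{\mu|z|}$. As $K\to\infty$, this ratio tends to $0$ locally uniformly in $z$, and uniformly in $A$. We fix $K$ so large that the term $|\chi|\varpi\fe(\e)$ is absorbed. We then have $|w''|\le(\mu^2+C\varpi)w$ and $e^{-\mu|z|}/C\le w\le Ce^{\mu|z|}$. Hence there are $L$ and $C$, independent of $A$, such that
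\[
\frac d{ds}\int\chi\e_1\e_2\le-\frac1C\int w\fe(\e)+C\fy .
\]
Moreover $\omega\le Cw$ on $|z|\le A$, and $\int\chi\e_1\e_2$ and $\fb$ are bounded. Lemma~\ref{three} with $\delta$ small now yields $\int^\infty(\fy+\int w\fe(\e))<\infty$. This proves \eqref{cut}, and shows that $\fm\to0$.

Finally, with $P(\sigma)=\int N_\sigma M_\sigma$, we have
\begin{equation}\label{split}
\int nm=P(\sigma)+\int(N\e_2+M\e_1)+\int\e_1\e_2 .
\end{equation}
The left-hand side is constant. The last term converges, by \eqref{E3} and \eqref{T1} with $\chi=1$. The middle term is uniformly continuous and square integrable, so it tends to $0$. Since $P'(V)\ne0$, $\sigma$ converges.
\end{proof}

\subsection{A wave at the front cannot slow down}

From now on we are in the transonic regime. Fix $D$ such that $\N[S_V(y-Vs)](0,y)\le\theta/4$ for $|y|\ge D-2$ and $V\in[\frac12,2]$.

\begin{prop}\label{loc}
There are $\epsilon_0>0$, a decreasing sequence $\epsilon_l\le\min(\epsilon_0/2,1/(2l))$ and constants $C_l\ge0$ $(l\ge1)$, depending only on $f$, such that the following holds for $\varrho$ small. Consider an $\epsilon_0$-chain with $s_0$ late and $X(s_0)\le y_0+D-2$.
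\begin{enumerate}
\item[(a)] We have $y_i\le X(s_0+i)\le y_i+D+1$.
\item[(b)] If $(s_0,y_0)$ is an $(\epsilon_l,V)$-point and $s_0$ is late, depending on $l$, then
\[
X(s_0+i-\tau)\le y_i-(V-1/l)\tau+C_l\qquad(0\le\tau\le i\le I).
\]
\item[(c)] If $I=\infty$, then $\sigma$ converges, $\fm\to0$, $\e$ is almost conservative, and
\[
\int^\infty\Big(\fm^2+\int\varpi\,\fe(\e)+\varpi_0(s,a(s))\Big)ds<\infty .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The constants are chosen in the order $L,A,\epsilon_0,\varrho$.

\underline{Step 1. Position of the front.} The choice of $\theta$ gives $X(i)\ge y_i$. As long as $X\le a+D$, we have $\N[U]\le\theta/2$ for $z\ge D-1$. This follows from the definition of a chain if $z\le D+D_0$, and from Lemma~\ref{mono} otherwise. Since $\dot a>\frac12$ and $\N[U]$ is continuous, the bound $X\le a+D$ persists on $[0,I]$. This proves (a). It also shows that $[\e]_y\le2\theta$ for $z\ge-A-1$.

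Since $\int_{|z|\le1}|U|^2\ge1/C$, \eqref{A12} gives $\varpi_0(s,a)\le C\fr$. As $2\nu_\sigma\ge1.6>\nu_0$, we get $\int\varpi_0\varpi^2\le C\fr$. Then \eqref{E3} becomes
\begin{equation}\label{bal}
\frac d{ds}\int\chi\e_1\e_2=\int\big(\chi_s\e_1\e_2+\chi_yF_3(\e)\big)-\T(\chi)+O\Big(\fm\int|\chi|\langle z\rangle\varpi|\e|+\|\chi\|_{W^{2,\infty}}\fr\Big).
\end{equation}
We set $\mathfrak s=\int\varpi(\e_1^2+\la^2\fe(\e))$.

\underline{Step 2. Smoothing.} Choose a smooth $\zeta_0>0$ with $\zeta_0=1$ on $\R_+$ and $\zeta_0^2=\omega e^{-z/10}$ for $z\le-1$. Put
\[
w_A=e^{A/10}\sech\Big(\frac{z-A}{10}\Big)\zeta_0^2\,\Theta(z+A)^2,\qquad\chi_A=\int_{-\infty}^zw_A .
\]
The following bounds are uniform in $A$. We have $\omega\le Cw_A$ on $[-A,A]$, $e^{-z/10}\le Cw_A$ on $\R_+$, and $|\chi_A|_2\le Ce^{z_+/10}$. On $\R_-$ we have $|w_A''|+((\sqrt{w_A})')^2\le C\omega\le C\varpi$. Apply \eqref{kato}, \eqref{absorb} and \eqref{T1} in \eqref{bal}, and use $e^{z/10}\varpi\le\delta e^{-z/10}+C_\delta\varpi$ on $\R_+$. This gives
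\begin{equation}\label{one}
\frac d{ds}\int\chi_A\e_1\e_2+\frac1C\int w_A\fe(\e)\le C(\mathfrak s+\fy)+C_A\fr .
\end{equation}

\underline{Step 3. Repulsion.} By Lemma~\ref{sol}, $N'\ge\varpi/C$ for $z\le-1$. So \eqref{T2} gives
\[
\T(1)\ge\frac1C\int\varpi\e_1^2-C\int_{z\ge-1}\varpi\e_1^2-C\la^2\int\varpi\fe(\e).
\]
Take $\chi=1+K\la^2\Phi(10\nu_\sigma z)$ in \eqref{bal}, so that $\chi_y$ is comparable to $K\la^2\varpi$. For $K$ large, the negative term of \eqref{kato} dominates the last term above. The two positive terms of \eqref{kato} contribute $O(K\varrho\,\mathfrak s)$, because $\la^2|\e_1|\le C\varrho$. For the same reason, the part of $\chi_s$ containing $\dot\sigma$ contributes $O(K\varrho\,\fm\,\mathfrak s^{1/2})$. No smallness of $\e$ far to the left is used here. Since $\varpi\le Ce^{-L/2}w_A$ for $z\ge L$, we obtain
\begin{equation}\label{two}
\frac d{ds}\int\chi\e_1\e_2+\frac{\mathfrak s}C\le C\fy+Ce^{-L/2}\int w_A\fe(\e)+C\fr .
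\end{equation}

\underline{Step 4. Boundary terms.} Let $\tilde\chi$ be $\chi_A$ or $\Phi(10\nu_\sigma z)$. For any $R>D$, it differs from a fixed multiple of $\Phi(z-R)$ by at most $C_{A,R}e^{-|z|/10}$. Moreover,
\[
\Big|\int\Phi(z-R)(nm-\e_1\e_2)\Big|\le Ce^{-R/10}\Big(1+\int e^{-|z|/10}|\e|^2\Big).
\]
Take $R$ large and use \eqref{M}. For every $\delta>0$, we get at late times
\[
\Big|\int\tilde\chi\e_1\e_2\Big|+\Big|\int(N\e_2+M\e_1)\Big|\le\delta+C_{A,\delta}\int e^{-|z|/10}|\e|^2 .
\]
Call $s$ \emph{regular} if the last integral is at most $\fb(s)$. Each interval $[i,i+1]$ contains a regular time.

Integrate \eqref{one} and \eqref{two} between regular times $s_1<s_2$. Use \eqref{split} and $|\frac d{ds}\int nm|\le\fr$. Fix $L$ large, and then apply Lemma~\ref{three} with a small constant, which fixes $A$ and $\epsilon_0$. For every $\delta>0$, and $s_1$ late depending on $\delta$, the result is
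\begin{equation}\label{lyap}
\frac1C\int_{s_1}^{s_2}(\mathfrak s+\fy)\le P(\sigma(s_2))-P(\sigma(s_1))+\delta+C_\delta\big(\fb(s_1)+\fb(s_2)\big).
\end{equation}

\underline{Step 5. Conclusion.} Along a chain, $\fy+\int e^{-|z|/20}|\e|^2$ has bounded integrals over unit time intervals. Thus \eqref{lyap} with $\delta=1$ gives $\int_1^{I-1}(\mathfrak s+\fy)\le C$. Since $e^{-|z|/10}\le\delta e^{-|z|/20}+C_\delta\varpi$, there are numbers $\beta_i\ge0$ with $\sum\beta_i\le C$ such that, for every $\delta$,
\[
\fb+\fm\le\delta+C_\delta\beta_i\qquad\text{on }[i,i+1].
\]
In case (b), $\fb(s_1)+|\sigma(s_1)-V|\le C\epsilon_l$ for $s_1\in[0,1]$. Since $P'\ge1/C$, \eqref{lyap} gives $\dot a\ge V-1/l-C(l)\beta_i$ on $[i,i+1]$, if $\epsilon_l$ is small. Integration and Step 1 prove (b).

In case (c), $\fb+\fm\to0$. Then \eqref{lyap} gives $\liminf P(\sigma)\ge\limsup P(\sigma)$, so that $\sigma$ converges. The other assertions follow from the integrability of $\mathfrak s+\fy+\fr$, from \eqref{bal} and from \eqref{T1}.
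\end{proof}

\section{Emergence of the next travelling wave}

\begin{lem}\label{touch}
For each $\epsilon>0$ there is an integer $J=J(\epsilon)$ such that, for every $K$, the following holds if $\varrho$ is small, depending on $\epsilon$ and $K$. Let $V\in[\frac34,\frac54]$, let $s_0$ be late, and assume that $\N[U](s_0,y_0)\ge\theta$ and
\begin{align*}
X(s_0-\tau)&\le y_0-(V-1/l)\tau+C_l&&(0\le\tau\le J,\ 1\le l\le J),\\
X(s_0+\tau)&\le y_0+(V+1/J)\tau+K&&(\tau\ge0).
\end{align*}
Then there is an $(\epsilon,V)$-point $(s_0,y_0')$ with $|y_0'-y_0|\le D-2$.
\end{lem}

It is essential that $J$ does not depend on $K$.

\begin{proof}
Otherwise, for each $J$ there are a constant $K$ and counterexamples with $\varrho\to0$, at arbitrarily late points, which we translate to the origin. We may assume that their speeds tend to some $V^J$. Their fronts satisfy $X(s)\le C_1+s/2$ for $s\le0$. Lemma~\ref{compact} and Proposition~\ref{kdv} give a limit $q^J\ge0$ which satisfies \eqref{pinch} with $V_-=\frac12$ and $V_+=V^J+1/J$.

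We bound $q=q^J$ independently of $J$ and $K$. Testing $q_{yy}+3q^2\le V_+q$ with a bump function bounds $\int_y^{y+1}q^2$. From $q\ge0$ and $q_{yy}\le C$ we get $q_y^2\le Cq$. Hence $q\le C$. Then $|q_{yy}|\le Cq$, which implies $|q_y|\le Cq$ since $q\ge0$. In particular, $q+|q_y|\le CW$, where $W=\int_y^\infty q$. Now
\[
W_s+V_+W_y=q_{yy}+3q^2-V_+q\le0,
\]
and $W(0,y)\le Ce^{-y/20}$ for $y\ge0$, by \eqref{ahead} as $s\to0^-$. Therefore $q+|q_y|\le Ce^{-(y-V_+s)/20}$ for $s\ge0$ and $y\ge V_+s$.

As $J\to\infty$, a subsequence of $q^J$ thus converges locally uniformly and boundedly to a solution $q^\infty$, while $V^J\to V$. This solution decays ahead of the function $Y$ given by $Y(s)=Vs$ for $s>0$ and $Y(s)=\inf_l((V-1/l)s+C_l)+1$ for $s\le0$. By Proposition~\ref{kdv}, $q^\infty$ is zero or a soliton of speed $V$. Both limits hold locally uniformly for the seminorm $\N$. Hence $\N[(q^\infty,q^\infty)](0,0)\ge\theta$, and $q^\infty$ is a soliton centred within $D-2$ of the origin at time $0$. Taking $J$ large, and then $\varrho$ small, contradicts the choice of the counterexamples.
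\end{proof}

\begin{proof}[Proof of Proposition~\ref{next}]
The remainder $U$ is a $\varrho$-remainder, where $\varrho\to0$ with $\varrho_*$. Let $\bar V=\limsup X(s)/s\in[\frac12,1]$.

Suppose first that $\bar V<\frac34$. Repeat the first computation in the proof of Lemma~\ref{mono}, with $\chi=\Phi(y-\frac45s)$ and $\ell(s)=\frac34s$. It gives $\int^\infty\!\int\Phi'(y-\frac45s)\fe<\infty$. Hence $y=\frac45s$ is a cut with $\tilde\iota=0$. Properties (a) and (b) are clear, and (c) follows from Lemmas~\ref{trunc} and \ref{mono}.

Suppose now that $\bar V\ge\frac34$. We construct an infinite chain. Set
\[
J_0=J(\epsilon_0/2),\quad J_1=\max(J(\epsilon_{J_0}),J_0,5),\quad l=2J_1,\quad J_2=J(\epsilon_l),\quad K=2J_2+C_l .
\]
Take $\varrho$ so small that Lemma~\ref{touch} holds for these three values of $\epsilon$, with the constant $K+D+1$.

\underline{Step 1. Extending a chain.} A late $(\epsilon_{J_0},V)$-point with $X(s_0)\le y_0+D-2$ starts an $\epsilon_0$-chain of length $J_0$. Suppose that such a chain has length $I\ge J_0$ and that, at $s=s_0+I$,
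\begin{equation}\label{future}
X(s+\tau)\le X(s)+(V+1/J_0)\tau+K\qquad(\tau\ge0).
\end{equation}
By Proposition~\ref{loc}, Lemma~\ref{touch} applies at $(s,y_I)$. It gives an $(\epsilon_0/2,V)$-point $(s,y')$, and necessarily $|y'-y_I|\le1$. The point $(s+1,y'+V)$ extends the chain.

We also note a consequence of the definition of $X$. If $V'>\frac12$ and $X(s')-V's'\le X(s)-V's$ on $[s-1,s]$, then $\N[U](s,X(s))\ge\theta$.

\underline{Step 2. The front makes no fast excursion.} Let $V=\bar V+1/J_1$ and $g(s)=X(s)-Vs$, so that $g\to-\infty$. We claim that, for late $s$,
\begin{equation}\label{noburst}
\sup_{s'\ge s}g(s')\le g(s)+K .
\end{equation}
Call $s_0$ a \emph{contact time} if $g\le g(s_0)$ on $[s_0-J_2,\infty)$. If \eqref{noburst} fails at $s$, a maximum point of $g$ on $[s,\infty)$ is a contact time, because $g\le g(s)+2J_2$ on $[s-J_2,s]$. It is therefore enough to exclude late contact times.

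Let $s_0$ be one. Lemma~\ref{touch} at $(s_0,X(s_0))$ gives an $(\epsilon_l,V)$-point. We extend the resulting chain as long as \eqref{future} holds. By Proposition~\ref{loc},
\[
X(s_0+i)\ge X(s_0)+(V-1/l)i-C_l .
\]
Since $V-1/l>\bar V$, the chain stops at some time $s$. There \eqref{future} fails, and so does \eqref{noburst}. We obtain a contact time $s_0'\ge s\ge s_0+1$ with $g(s_0')\ge g(s)+K$. Therefore
\[
X(s_0')-X(s_0)\ge(V-1/l)(s_0'-s_0).
\]
Iterating gives $\bar V\ge V-1/l$, which is false. This proves \eqref{noburst}.

\underline{Step 3. Conclusion.} Now take $V=\bar V$. The function $X(s)-(\bar V-1/J_1)s$ is unbounded above. So there are arbitrarily late times $s_0$ at which it is at least equal to all its earlier values. By \eqref{noburst}, Lemma~\ref{touch} applies at $(s_0,X(s_0))$ and gives an $(\epsilon_{J_0},\bar V)$-point. By \eqref{noburst} again, \eqref{future} holds at all later times. The chain is therefore infinite.

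Proposition~\ref{loc}(c) provides $\sigma$ and $a$. Since $X-a$ is bounded, $\sigma\to\bar V\in[\frac34,1]$. The function $\Gamma-a$ is Lipschitz and bounded below, and $e^{-\nu_0|\Gamma-a|}$ is integrable. Hence $\Gamma-a\to+\infty$. We let $\tilde\xi,\tilde c$ correspond to $a,\sigma$, with $\tilde\iota=1$, so that (a) and (b) hold. For $x\ge\tilde\xi-R$ and late times, $Q-\tilde Z=(\mathcal R-\tilde Z)+Z$. Thus \eqref{cut} follows from Proposition~\ref{loc}(c) and from (b).

The pair in (c) is almost conservative by Proposition~\ref{loc}(c) and Lemma~\ref{trunc}. Finally, the $L^2$-norm of $\e_1$ on unit boxes in $\{z\ge-1\}$ tends to $0$ uniformly. For bounded $z$ this follows from Proposition~\ref{loc}(c), and for large $z$ from \eqref{M}. Uniform continuity completes the proof of (c).
\end{proof}

\appendix
\section{The travelling waves and the transonic regime}\label{app}

\begin{lem}\label{sol}
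In both regimes, $S_\sigma$ depends in a $C^1$ way on $\sigma$, and
\[
|\p_y^lS_\sigma|\le Ce^{-\nu_\sigma|y|}\quad(l\le3),\qquad|\p_\sigma\p_y^lS_\sigma|\le C\langle y\rangle e^{-\nu_\sigma|y|}\quad(l\le2).
\]
The same bounds hold for $\la^{-2}(N_\sigma-M_\sigma)$. In the transonic regime, $N_\sigma(y)\to q_\sigma(y)$ in $C^1_\loc$ of $(\sigma,y)$ as $\la\to0$. Moreover, $N_\sigma'\ge e^{\nu_\sigma y}/C$ for $y\le-1$, and $P'(\sigma)\ge1/C$.
\end{lem}

\begin{proof}
Equations \eqref{TW} read $M=c\,b(N)N$ and $N'^2=\nu_\sigma^2N^2-H_\la(N)$. Here $H_\la$ is of class $C^3$, does not depend on $\sigma$, and vanishes at $0$ with its first two derivatives. Since $4(1-\eta)F(1-\eta)=\eta^2+\frac k3\eta^3+o(\eta^3)$, we have $H_\la(N)\to2N^3$ in $C^3_\loc$ as $\la\to0$. Also $\nu_\sigma^2=\sigma-\la^2\sigma^2/4$.

A soliton solves $N''=\nu_\sigma^2N-\frac12H_\la'(N)$ with $N'(0)=0$, where $N(0)$ is the first zero of $\nu_\sigma^2N^2-H_\la(N)$ on one side of the origin. This zero is simple, since $N$ is not constant. For small $\la$, there is such a zero near $\sigma/2$. The implicit function theorem and the dependence of solutions on parameters give the branch, the local bounds and the convergence.

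For $y\le-1$, we have $(\ln|N|)'=(\nu_\sigma^2-H_\la(N)/N^2)^{1/2}$. The right-hand side is bounded below, is uniformly $C^1$ in $(N,\sigma)$, and equals $\nu_\sigma+O(N)$. So $|N|$ and $|N'|$ are comparable to $e^{\nu_\sigma y}$, and Gronwall's lemma gives $|\p_\sigma\ln|N||\le C\langle y\rangle$. The other bounds follow from the equations. By dominated convergence, $P'(\sigma)\to\frac d{d\sigma}\int q_\sigma^2>0$ uniformly on $[\frac12,2]$.
\end{proof}

\end{document}
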